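\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{hyp}{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sO}{\mathscr{O}^{\mathrm{la}}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fF}{\mathfrak{F}}
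\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gy}{Gy}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\diag}{diag}

\title{Classicality of overconvergent Siegel modular forms of singular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in every genus $g\geq 2$, that a finite slope overconvergent Siegel cuspidal eigenform of weight $(k_1,\ldots,k_{g-1},g)$ is classical if and only if its Galois representation is Hodge--Tate at $p$. We assume that this representation has Zariski dense image and that the $U_p$-eigenvalue is simple and non-critical. No residual or multiplicity one hypothesis is needed. The proof attaches to every overconvergent form of such a weight a class in completed cohomology which vanishes exactly when the form is classical. We then identify this class with the failure of the overconvergent Eichler--Shimura decomposition.
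\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theorem of R. Coleman \cite{Col} says that an overconvergent eigenform of weight $k$ and slope less than $k-1$ is classical. In weight one this criterion is empty, and classicality has to be read off from the Galois representation. K. Buzzard and R. Taylor \cite{BT} did so by gluing companion forms. L. Pan \cite{Pan} later found another explanation: in weight one the $p$-adic Eichler--Shimura decomposition breaks down, and the nilpotent part of the Sen operator is the obstruction to classicality.

For Siegel modular forms of genus $g$ and weight $k_1\geq\cdots\geq k_g$, small slope criteria are available when $k_g>g$ (\cite{AIP,BPS,BP}). The analogue of weight one is the wall $k_g=g$, which carries the holomorphic limits of discrete series. H. Diao, G. Rosso and J.-F. Wu construct an Eichler--Shimura morphism for overconvergent Siegel forms of any genus, and split it away from the zeros of a Sen determinant (\cite[\S 6.3]{DRW}). On the wall two Sen weights collide and that argument does not apply. For $g=2$ and ordinary forms of weight $(2,2)$, G. Boxer, F. Calegari, T. Gee and V. Pilloni \cite{BCGP} extend Pan's theorem under a multiplicity hypothesis. This is the key step in their proof of the modularity of many abelian surfaces.

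The goal of this paper is to treat the whole wall, in every genus and beyond the ordinary case.

\subsection{The classicality theorem}

Fix $\kappa=(k_1,\ldots,k_g)$ with $k_1\geq\cdots\geq k_g=g$. Put $h_i=k_i-i$ and $h=\sum h_i$, so that $h_1>\cdots>h_g=0$. Let $f$ be an overconvergent cuspidal eigenform of weight $\kappa$, Iwahori level and finite slope. By interpolation it has a standard Galois representation $r_f$ of dimension $2g+1$, with Sen weights
\[
\pm h_1,\ \ldots,\ \pm h_{g-1},\ 0,\ 0,\ 0 .
\]
Let $u$ be the eigenvalue on $f$ of the normalised Hecke operator of $\diag(p1_g,p^{-1}1_g)$ (see \S\ref{ss:forms}). Up to a root of unity, $u$ is the square of the usual $U_p$-eigenvalue.

\begin{hyp}[R]
The space $D_{\mathrm{cris}}\big((\wedge^g r_f)(-h)|_{G_{\Q_p}}\big)^{\varphi=u}$ has dimension at most one and meets $\mathrm{Fil}^1$ trivially.
\end{hyp}

In words, $u$ is simple and non-critical. By weak admissibility, the second condition is automatic if $v_p(u)<h_{g-1}$.

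\begin{Theorem}\label{main}
Suppose that $r_f$ has Zariski dense image in $\SO_{2g+1}$.
\begin{enumerate}
\item[(i)] If $f$ is classical, then $r_f$ is Hodge--Tate at $p$.
\item[(ii)] If $r_f$ is Hodge--Tate at $p$ and (R) holds, then $f$ is classical.
\end{enumerate}
\end{Theorem}

The conclusion of (ii) concerns the form $f$ itself and not only its eigenvalues. In Theorem \ref{refined} we also determine which generalised eigenforms are classical.

If $f$ is ordinary, the semisimplification of $r_f|_{G_{\Q_p}}$ is $1\oplus\bigoplus_i(\psi_i\chi^{h_i})^{\pm1}$, where $\chi$ is the cyclotomic character and the $\psi_i$ are unramified.

\begin{Corollary}\label{ordinary}
Suppose that $f$ is ordinary, that $\psi_g^2\neq1$, and that $r_f$ has Zariski dense image in $\SO_{2g+1}$. Then $f$ is classical if and only if $r_f$ is Hodge--Tate at $p$.
\end{Corollary}

\begin{Remark}
The closest earlier result is the theorem of \cite[\S 4.12]{BCGP}, for ordinary forms of genus two and weight $(2,2)$ with de Rham Galois representation. Besides a large image condition, it assumes residual irreducibility and the equality of the dimensions of several Hecke eigenspaces. That equality is then checked by a separate multiplicity one argument. We need neither assumption. On the other hand, \emph{loc.\ cit.} allows certain induced representations and does not require (R), so it is not a special case of our theorem. For regular parallel weights on Hilbert modular varieties, see the recent work of Y. Jiang \cite{Jia}.
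\end{Remark}

\subsection{The obstruction class}

Let $\Pi_C$ be the space of locally analytic vectors in the middle degree completed cohomology of the Siegel modular variety, with coefficients in $C=\mathbf{C}_p$. Cup product with a local cohomology class on the flag variety attaches to every overconvergent form $f$ a highest weight vector $\iota(f)\in\Pi_C$. For $g=1$ this construction is due to S. Howe \cite{How}. The next theorem makes no assumption on Galois representations.

\begin{Theorem}\label{obstruction}
Let $f$ be an overconvergent form of weight $\kappa$.
\begin{enumerate}
\item[(i)] The form $f$ is classical if and only if $\iota(f)=0$. Here $f$ may have any level at $p$, and need not be cuspidal or an eigenform.
\item[(ii)] If $f$ is a cuspidal eigenform of Iwahori level and finite slope, there is a highest weight vector $w\in\Pi_C$ in the generalised eigenspace of $f$ such that the Sen operator $\Theta$ satisfies $\Theta w=\iota(f)$ and $\Theta^2w=0$.
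\end{enumerate}
\end{Theorem}

Thus the finite slope cohomology has no Hodge--Tate decomposition at a non-classical cuspidal eigenform of weight $\kappa$.

We briefly describe the proofs. For (i), we twist by the inverse of the Hodge line bundle. This moves the weight off the wall, and it makes a Kodaira type vanishing theorem of K.-W. Lan and Pan \cite{LP} available. As in their paper, a translation operator relates the twisted and untwisted cohomology. If $\iota(f)=0$, the twisted class generates a finite dimensional representation, and an Eichler--Shimura map turns it into a classical form. That form is $f$, by a restriction argument modelled on Howe's.

For (ii), we put $f$ in a family $F$, which gives a family $A(F)$ of classes with Sen eigenvalue $0$. Using one Schubert line, we write down a second family with Sen eigenvalue $k_g-g$ which agrees with $A(F)$ along the wall. This explicit congruence takes the place of the comparison of Sen and Cousin maps in \cite{BCGP}. It is also what removes the multiplicity hypothesis: under (R), it forces $\iota$ to be divisible, as a map of Hecke modules, by the off-diagonal entry of the Sen operator.

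Several cases remain outside our reach: higher coherent cohomology, small Galois image, and a Galois criterion at infinite slope. We do not know whether (R) can be removed. For $\mathrm{U}(3)$ there are critical non-classical eigenforms with classical eigenvalues (\cite{HHS}), so some condition may well be necessary.

\subsection{Plan of the paper}

In \S\ref{s:setup} we fix notation and recall the geometric results that we use. The class $\iota(f)$ is defined in \S\ref{s:obstruction}, where we prove Theorem \ref{obstruction}(i). The congruence is constructed in \S\ref{s:congruence}. In \S\ref{s:galois} we determine the Galois action on finite slope cohomology and deduce the remaining statements.

\section*{Conventions and notations}
\begin{itemize}
\item $g\geq2$ and $d=g(g+1)/2$. The prime $p$ is arbitrary, and the tame level is the principal level $N\geq3$, prime to $p$.
\item $E\subset C$ is a finite extension of $\Q_p$, enlarged whenever convenient. Eigenforms are defined over $E$.
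\item The Sen operator of an $E$-linear representation $V$ is viewed as a $C$-linear endomorphism of $V\otimes_EC$. It equals $1$ for $\chi$. On $D_{\mathrm{cris}}(\Q_p(-1))$ we have $\varphi=p$, and the filtration jumps at $1$.
\item Hecke operators act on toroidal compactifications only after refining cone decompositions. Our constructions are compatible with refinement, and we suppress it.
\end{itemize}

\section{Siegel modular varieties at infinite level}\label{s:setup}

\subsection{Groups and the flag variety}

Let $G=\mathrm{GSp}_{2g}$ act on a symplectic space with basis $v_1,\ldots,v_{2g}$, where $v_i$ is paired with $v_{2g+1-i}$. Let $T\subset B$ be the diagonal torus and the upper triangular Borel subgroup. Let $N_B$ be the unipotent radical of $B$, $\rho$ the half sum of the positive roots, and $\nu$ the similitude character. For $i\leq g$ define $\varepsilon_i$ so that $v_{2g+1-i}$ has weight $-\varepsilon_i$. Then $v_i$ has weight $\varepsilon_i+\nu$, the long simple root is $\alpha=2\varepsilon_g+\nu$, and $\langle\varepsilon_i,\alpha^\vee\rangle=\delta_{ig}$. We fix a non-zero $Y\in\fg_{-\alpha}$. For $\xi=\sum\xi_i\varepsilon_i+\xi_0\nu$ put $|\xi|^2=\xi_1^2+\cdots+\xi_g^2$.

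Let $P$ be the stabiliser of the Lagrangian $x_0=\langle v_1,\ldots,v_g\rangle$, with Levi subgroup $M$ and Lie algebra $\fm\oplus\fn$. Put $\Fl=G/P$. We use the weights
\[
\varpi=\sum\varepsilon_i,\qquad 2\rho_n=(g+1)\varpi+d\nu,\qquad \kappa=\sum k_i\varepsilon_i,\qquad\lambda=\kappa-2\rho_n .
\]
The line $\det T_{x_0}\Fl$ has weight $-2\rho_n$, and $(\lambda+\rho)_i=h_i$. Let $\mathscr{Q}$ be the universal quotient bundle on $\Fl$, and put $\cO(1)=\det\mathscr{Q}$ and $\sV=(\mathscr{Q}^\kappa)^\vee$. The fibre of $\cO(-1)$ at $x_0$ has weight $\varpi$. That of $\sV$ is the irreducible representation of $M$ with highest weight $\kappa$; let $v_\kappa$ be a highest weight vector in it.

For $y$ in the big cell, let $\bar n(y)$ be the element of the opposite unipotent radical with $\bar n(y)x_0=y$. Define $j(\gamma,y)\in P$ by $\gamma\bar n(y)=\bar n(\gamma y)j(\gamma,y)$.

\subsection{Locally analytic functions}

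Let $\cX$ be the limit, over all levels at $p$, of the toroidally compactified Siegel modular varieties over $C$. We let groups act on the left. The Hodge--Tate period map $\pi:\cX\to\Fl$ identifies $\pi^*\mathscr{Q}$, Galois equivariantly, with the Hodge bundle $\omega$ of the dual abelian variety. Put $\cZ=\pi^{-1}(x_0)$. Let $\sO$ be the sheaf of locally analytic functions on the topological space of $\cX$. Write $\widetilde H^i$ for completed cohomology with coefficients in $E$, and put $\Pi=\widetilde H^{d,\mathrm{la}}$ and $\Pi_C=(\widetilde H^d\widehat\otimes_EC)^{\mathrm{la}}$.

Let $\fn^0\subset\mathfrak p^0\subset\fg\otimes\cO_{\Fl}$ be the homogeneous subbundles with fibres $\fn$ and $\mathrm{Lie}\,P$ at $x_0$. By a \emph{$\cD$-module} on $\Fl$ or on $\cX$ we mean a sheaf of $\cO_{\Fl}$-modules with a compatible action of $\fg$, on which $\fn^0$ acts by zero. Homogeneous bundles attached to representations of $M$ are examples, and tensor products of $\cD$-modules are $\cD$-modules.

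On a $\cD$-module, $\mathfrak p^0/\fn^0$ acts linearly. Hence the centre $Z(\fm)$ of $U(\fm)$ acts by endomorphisms which commute with $\cO_{\Fl}$ and $\fg$. We view $z\in Z(\fm)$ as a polynomial function of a weight $\xi$, normalised so that $z$ acts on a highest weight vector of weight $\mu$ by $z(\mu-2\rho_n+\rho)$. With this normalisation $Z(\fg)$ acts on every $\cD$-module through the Harish-Chandra inclusion $Z(\fg)\subset Z(\fm)$, and $Z(\fm)$ acts on $\sV$ by evaluation at $\lambda+\rho$.

\begin{Theorem}[Rodr\'iguez Camargo, Lan--Pan]\label{input}\
\begin{enumerate}
\item[(i)] There is an equivariant isomorphism $H^d(\cX,\sO)\cong\Pi_C$.
\item[(ii)] The sheaf $\sO$ is a $\cD$-module.
\item[(iii)] The Sen operator on $\Pi_C$ is induced by an element of $Z(\fm)$ acting on $\sO$.
\item[(iv)] $H^i(\cX,\sO(-1))=0$ for $i<d$.
\item[(v)] A non-zero element of $Z(\mathfrak{sp}_{2g})$ kills $\widetilde H^{i,\mathrm{la}}$ for all $i<d$.
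\end{enumerate}
\end{Theorem}

Parts (i)--(iii) are \cite[Theorems 1.1.8--1.1.10]{RC}, and (v) is \cite[Theorem 1.1.2]{LP}. Part (iv) is \cite[Theorem 2.1.8]{LP}, which rests on a theorem of Bhatt, applied to $\det\omega$ and to the local systems of analytic functions on the level subgroup; see \cite[\S 1.2]{LP}.

\subsection{Overconvergent forms and their families}\label{ss:forms}

\begin{Definition}\label{def:forms}
An \emph{overconvergent form of weight $\kappa$} is a germ along $\cZ$ of a $\fg$-invariant section of $\sV^\vee\otimes\sO$, that is, of a morphism of $\cD$-modules $f:\sV\to\sO$. It is \emph{classical} if it extends to such a section over all of $\cX$.
\end{Definition}

A locally analytic section over a quasi-compact open is $\fg$-invariant exactly when it comes from finite level. So these are the usual notions for sections of $\omega^\kappa$. Forms of Iwahori level give $B(\Z_p)$-invariant germs.

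For $\delta=\mu(p)$ with $\mu$ a dominant cocharacter of $T$, put $U_\delta=\sum_n n\delta$, where $n$ runs over $N_B(\Z_p)/\delta N_B(\Z_p)\delta^{-1}$. This acts on $\Pi^{N_B(\Z_p)}$. On forms of weight $\kappa$ we let $U_\delta$ act by $\lambda(\delta)\sum_nn\delta$. The number $u$ is the eigenvalue of $U_{\delta_0}$ for $\delta_0=\diag(p1_g,p^{-1}1_g)$. Let $\cH$ be the $E$-algebra generated by the $U_\delta$ and the spherical Hecke operators away from $Np$.

Let $\cU$ be a small closed polydisc around $0$, with coordinates $t=(t_1,\ldots,t_g)$ and ring of functions $R$. We shrink it freely. Put $\kappa_t=\kappa+\sum t_i\varepsilon_i$ and $\lambda_t=\lambda+\sum t_i\varepsilon_i$. These are characters $B(\Z_p)\to R^\times$, with the convention $a^{t_i}=\exp(t_i\log a)$. Let $B_r\subset P_r\subset G_r$ be the affinoid subgroups of elements congruent to $1$ modulo $p^r$.

We use the perfectoid description of families (\cite[\S 3]{DRW}, and \cite[\S 6]{BP} for all $p$). Near $\cZ$, and for $r$ large, a family of weight $\kappa_t$ is an $R$-valued function $F(x,a)$ of pairs $(x,a)\in\cX\times G_r$ with $ax_0=\pi(x)$. It satisfies
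\[
F(x,ab)=\kappa_t(b)F(x,a)\quad(b\in B_r),\qquad F(\gamma x,\gamma a)=F(x,a)\quad(\gamma\in G_r(\Q_p)).
\]
The group $B(\Q_p)$ acts on germs of such functions by $(\gamma*F)(x,a)=F(\gamma^{-1}x,\gamma^{-1}a\gamma)$. At Iwahori level, $B(\Z_p)$ acts through $\kappa_t$, and $U_\delta F=(2\rho_n)(\delta)^{-1}\sum_n(n\delta)*F$. A form $f$ as in Definition \ref{def:forms} gives the function $f(av_\kappa)(x)$, of weight $\kappa$.

Now let $f$ be a cuspidal eigenform of Iwahori level and finite slope. Finite slope cuspidal families form projective modules whose formation commutes with specialisation (\cite[\S 8.2]{AIP}, \cite[\S 6]{BP}). Localising at the eigenvalues of $f$ and extending scalars, we obtain a finite free $C[[t]]$-module $\fF$ with an action of $\cH$, spanned by families defined over $E$. The quotient $\fF/(t)\fF$ is the generalised eigenspace of $f$ among locally analytic overconvergent cusp forms. It contains the generalised eigenspace $S^\dagger_f$ of $f$ among the cusp forms of Definition \ref{def:forms} of Iwahori level.

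For a family $F$ put $\Phi(x)=F(x,\bar n(\pi x))$. For $\gamma\in G_r(\Q_p)$ we have
\begin{equation}\label{law}
\Phi(\gamma x)=F\big(x,\bar n(\pi x)\,j(\gamma,\pi x)^{-1}\big).
\end{equation}
The same formula shows that $m\mapsto F(\,\cdot\,,\bar n\,m)$ is an analytic function on $P_r$ with values in $G_r$-analytic vectors. In particular $\Phi$ expands as a section of $\sO[[t]]$, and congruences for $j$ give congruences in $\sO[[t]]$.

\section{The obstruction class}\label{s:obstruction}

\subsection{Cup products}

Consider the algebraic local cohomology groups
\[
Q=H^d_{x_0}(\Fl,\sV),\qquad Q_+=H^d_{x_0}(\Fl,\sV(-1)).
\]
In each of them, the classes killed by the ideal of $x_0$ form the fibre of the bundle tensored with $\det T_{x_0}\Fl$. The opposite nilradical acts by translations on the big cell, so it generates the whole group freely from this subspace. Thus $Q$ and $Q_+$ are generalised Verma modules, with highest weight vectors $v_\lambda$ and $v_+$ of weights $\lambda$ and $\lambda+\varpi$.

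By Bott's theorem $\sV$ has no cohomology, while $\sV(-1)$ has cohomology only in degree $d$. The group $V_+=H^d(\Fl,\sV(-1))$ is the irreducible representation of highest weight $\lambda+\varpi$. By Serre duality $Q_+\to V_+$ is surjective. Since $\langle\lambda+\varpi,\alpha^\vee\rangle=0$, the standard presentation of $V_+$ shows that the kernel is generated by $Yv_+$.

An overconvergent form $f$ induces, by excision, $\fg$-linear maps
\[
f_*:Q\to H^d_{\cZ}(\cX,\sO)\to\Pi_C,\qquad f_+:Q_+\to H^d_{\cZ}(\cX,\sO(-1))\to H^d(\cX,\sO(-1)).
\]

\begin{Definition}
The \emph{obstruction class} of $f$ is $\iota(f)=f_*(v_\lambda)$.
\end{Definition}

If $f$ is classical, then $f_*$ factors through $H^d(\Fl,\sV)=0$, so $\iota(f)=0$.

\subsection{An Eichler--Shimura map}

\begin{Proposition}\label{residue}
If $f_+$ factors through $V_+$, then $f$ is classical. If $f_+=0$, then $f=0$.
\end{Proposition}

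\begin{proof}
\textbf{Step 1.} Let $\sF$ be either $\sV$ on $\Fl$ or $\sO$ on $\cX$. In both cases $\sF(-1)$ has no cohomology below degree $d$; for $\sO$ this is Theorem \ref{input}(iv). Writing $C^\bullet$ for the Chevalley--Eilenberg complex, we get
\[
\Hom_\fg\big(V_+,H^d(\sF(-1))\big)=\mathbb H^d\big(C^\bullet(\fg,V_+^\vee\otimes\sF(-1))\big).
\]
Extend cochains $\cO_{\Fl}$-linearly, restrict them to $\fn^0$, and project to the top cohomology of $\fn^0$. As $\fn^0$ kills $\sF(-1)$, this top cohomology is
\[
(V_+^\vee\otimes\cO_{\Fl})_{\fn^0}\otimes\det(\fn^0)^\vee\otimes\sF(-1)=\sV^\vee\otimes\sF .
\]
Here we used $V_+^{\fn}=\sV(-1)(x_0)\otimes\det T_{x_0}\Fl$ and $\fn^\vee=T_{x_0}\Fl$. This map of complexes is $\fg$-equivariant, and $\fg$ acts trivially on the hypercohomology of its source. We obtain a Lie algebra version of the edge map of \cite[\S 5.2]{DRW},
\[
\res:\Hom_\fg\big(V_+,H^d(\sF(-1))\big)\longrightarrow H^0(\sV^\vee\otimes\sF)^\fg .
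\]
For $\sF=\sV$ the target is $C$. Put $c=\res(\mathrm{id})$.

\textbf{Step 2.} We claim that $c\neq0$. For every homogeneous bundle $\mathscr E$ there is a functorial restriction map $\mathbb H^i(C^\bullet(\fg,\mathscr E))\to H^i(\fn,\mathscr E(x_0))$. The scalar $c$ is the image of $\mathrm{id}$ for $\mathscr E=V_+^\vee\otimes\sV(-1)$.

Let $m_0$ be a central element of $\fm$ acting on $\fn$ by $1$. The $P$-module $\fn+Cm_0$ defines an equivariant extension of $\cO_{\Fl}$ by $\Omega^1$. Its class restricts to $-\mathrm{id}\in\Hom(\fn,\fn)=H^1(\fn,\Omega^1(x_0))$. The $d$-th cup power of this class restricts to $\pm d!$. Hence restriction is injective on the line $\mathbb H^d(C^\bullet(\fg,\Omega^d))=H^d(\Fl,\Omega^d)$. Serre duality gives an equivariant map $V_+^\vee\otimes\sV(-1)\to\Omega^d$ which sends $\mathrm{id}$ to $\dim V_+\neq0$. The claim follows by functoriality.

\textbf{Step 3.} Suppose that $f_+$ factors through $V_+$, and put $f^{\mathrm{cl}}=\res(f_+)$. This is a classical form. Let $x\in\cZ$, let $I_{x_0}$ be the ideal of $x_0$, and put $V_0=V_+^\fn$. The image of $f^{\mathrm{cl}}$ in $(\sV^\vee\otimes\sO)_x/I_{x_0}$ can be computed after restricting from $\fg$ to $\fn$ and from $V_+$ to $V_0$. It is the image of $f_+|_{V_0}$ under
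\[
\Hom_\fn\big(V_0,H^d(\sO(-1))\big)=\mathbb H^d\big(C^\bullet(\fn,V_0^\vee\otimes\sO(-1))\big)\to H^d\big(\fn,V_0^\vee\otimes\sO(-1)_x/I_{x_0}\big).
\]
Now $V_0$ lifts to the $\fn$-invariant subspace of $Q_+$ killed by $I_{x_0}$. This lift is a class in
\[
\mathbb H^d_{x_0}\big(\Fl,C^\bullet(\fn,V_0^\vee\otimes\sV(-1))\big).
\]
Its restriction to the fibre at $x_0$ is $c$. If instead we multiply it by $f$ and forget supports, we get $f_+|_{V_0}$. Multiplication by $f$ commutes with passage to fibres, so $f^{\mathrm{cl}}-cf$ vanishes at every point of $\cZ$.

The section $f^{\mathrm{cl}}-cf$ comes from finite level. There, the image of $\cZ$ is the closure of an open and closed part of the ordinary locus (\cite[\S III.3]{Sch}). The finite level spaces are normal, so a section vanishing on this open set vanishes near its closure. Hence $f=c^{-1}f^{\mathrm{cl}}$, which proves both assertions.
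\end{proof}

\subsection{A translation operator}

Let $V_\varpi=H^0(\Fl,\cO(1))^\vee$, with highest weight vector $v_\varpi$. The trivial bundle $V_\varpi\otimes\cO_{\Fl}$ has a homogeneous filtration whose graded pieces come from representations of $M$ and whose first step is $\cO(-1)$. Let $\Omega\in Z(\fg)$ be the Casimir element $\xi\mapsto|\xi|^2$. For a $\cD$-module $\sF$, consider the endomorphism
\[
\tau=\prod_{\mu\neq\varpi}\big(\Omega-|\xi+\mu|^2\big)
\]
of $V_\varpi\otimes\sF$. The product runs over the weights of $V_\varpi$ with multiplicity. It is a polynomial in $\Omega$, which acts diagonally, with coefficients in $Z(\fm)$, which act on $\sF$.

Kostant's theorem \cite{Kos} says that for a finite dimensional $\fm$-module $V'$ and $z\in Z(\fm)$ acting diagonally, the product of the $z-z(\xi+\mu)$ over the weights $\mu$ of $V'$ is zero in $\End(V')\otimes U(\fm)$. Applying this to each graded piece other than the first, we see that
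\[
\tau:V_\varpi\otimes\sF\longrightarrow\sF(-1).
\]
This map is $\fg$-linear and functorial in $\sF$. On the subsheaf $\sF(-1)$ it is induced by the action on $\sF$ of
\[
z_\tau(\xi)=\prod_{\mu\neq\varpi}\big(|\xi+\varpi|^2-|\xi+\mu|^2\big)\in Z(\fm).
\]
The weights of $V_\varpi$ have coordinates $\mu_i\in\{0,\pm1\}$ for $1\le i\le g$, and $h_1>\cdots>h_g=0$. So exactly one factor vanishes at $\xi=\lambda+\rho$. It belongs to $\mu=\varpi-\alpha$ and equals $4\xi_g$. Therefore
\begin{equation}\label{simplezero}
z_\tau(\lambda_t+\rho)\in t_g\cdot C[[t]]^\times .
\end{equation}

\begin{proof}[Proof of Theorem \ref{obstruction}(i)]
We compute $\tau$ on $e=Yv_\varpi\otimes v_\lambda\in V_\varpi\otimes Q$, where $\xi=\lambda+\rho$. Put $c_0=|\xi+\varpi|^2=|\xi+\varpi-\alpha|^2$. Every positive root vector kills $e$, except the one for $\alpha$, which sends $e$ to a non-zero multiple of $v_\varpi\otimes v_\lambda$. The usual formula for the Casimir element shows that $(\Omega-c_0)e$ is a non-zero multiple of $Y(v_\varpi\otimes v_\lambda)$. On this vector $\Omega$ acts by $c_0$, so the remaining factors of $\tau$ act by a non-zero scalar. The map $Q_+\to V_\varpi\otimes Q$ is injective and sends $v_+$ to $v_\varpi\otimes v_\lambda$. Hence $\tau(e)$ is a non-zero multiple of $Yv_+$.

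By functoriality, $f_+(Yv_+)$ is a multiple of $\tau(Yv_\varpi\otimes\iota(f))$. So if $\iota(f)=0$, then $f_+$ factors through $V_+$, and $f$ is classical by Proposition \ref{residue}. The converse was noted above.
\end{proof}

\section{A congruence between highest weight vectors}\label{s:congruence}

\subsection{Gysin maps}

In this section we write $\sO$ also for $\pi_*\sO$. Let $X\subset\Fl$ be a smooth closed subvariety of dimension $n$, with ideal $I_X$ and normal bundle $\mathscr N_X$. Tensor the fundamental class $\det\mathscr N_X\to\cO_{\Fl}[d-n]$ with $\sO$ in the derived sense. The source becomes a complex in degrees $\leq0$ on the adic space of $X$, which has cohomological dimension $n$. Taking $H^n$ therefore gives a map
\[
\Gy_X:H^n(X,\sO/I_X\otimes\det\mathscr N_X)\longrightarrow H^d(\Fl,\sO)\longrightarrow\Pi_C .
\]
It is functorial in the sheaf. It is equivariant for the stabiliser of $X$ in $G(\Q_p)$ and for Hecke operators away from $p$, and for the Galois group if $X$ is defined over $\Q_p$. Up to sign, these maps are transitive in $X$.

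Let $\theta$ be a basis of $\det T_{x_0}\Fl$, normalised so that $v_\lambda=v_\kappa\otimes\theta$. For a family $F$ put
\[
A(F)=\Gy_{x_0}(\Phi\otimes\theta)\in\Pi_C[[t]],\qquad A_+(F)=\Gy_{x_0}(\Phi\otimes v_\varpi\otimes\theta)\in H^d(\cX,\sO(-1))[[t]],
\]
and extend linearly to $\fF$. If $F$ specialises to $f'\in S^\dagger_f$, their constant terms are $\iota(f')$ and $f'_+(v_+)$. Write $\tau_+(w)=\tau(v_\varpi\otimes w)$.

\begin{Lemma}\label{Afamily}\
\begin{enumerate}
\item[(i)] The map $A$ is $\cH$-linear, and $B(\Z_p)$ acts on $A(F)$ through $\lambda_t$. If $F$ is defined over $E$, then $G_E$ fixes $A(F)$.
\item[(ii)] We have $\tau_+(A(F))=z_\tau(\lambda_t+\rho)A_+(F)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $\gamma\in B(\Q_p)$ we have $j(\gamma,x_0)=\gamma$. So the function attached to $\gamma*F$ is congruent to $\gamma\Phi$ modulo $I_{x_0}$, and (i) follows from the equivariance of $\Gy_{x_0}$.

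The inclusion $\sO(-1)\subset V_\varpi\otimes\sO$ sends $A_+(F)$ to $v_\varpi\otimes A(F)$. Hence $\tau_+(A(F))=\Gy_{x_0}(z_\tau\Phi\otimes v_\varpi\otimes\theta)$. Differentiating \eqref{law} shows that the class of $\Phi$ modulo $I_{x_0}$ is a highest weight vector of weight $\kappa_t$. So $z_\tau$ acts on it by $z_\tau(\lambda_t+\rho)$.
\end{proof}

\subsection{The congruence}

\begin{Proposition}\label{congruence}
Let $F$ be a family defined over $E$. After enlarging $E$, there is $A'\in\Pi_C[[t]]$ on which $B(\Z_p)$ acts through $\lambda_t$, such that
\[
A'\equiv A(F)\pmod{t_g},\qquad\sigma A'=\chi(\sigma)^{t_g}A'\quad(\sigma\in G_E).
\]
\end{Proposition}

\begin{proof}
\textbf{Step 1.} Let $\ell\cong\mathbf P^1$ be the $B$-stable line of Lagrangians $\langle v_1,\ldots,v_{g-1},v_g+zv_{g+1}\rangle$. Consider the sections
\[
e_1=v_g\wedge v_{g+2}\wedge\cdots\wedge v_{2g},\qquad e_2=v_{g+1}\wedge v_{g+2}\wedge\cdots\wedge v_{2g}
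\]
of $\cO(1)$. The coordinate $z$ extends to the big cell as $-e_1/e_2$. Let $\vartheta$ be the translation invariant basis of $\det\mathscr N_\ell$ near $x_0$ with $\partial_z\wedge\vartheta=\theta$ at $x_0$.

A section $s$ of $\sO/I_\ell\otimes\det\mathscr N_\ell$ over the circle $|z|=|p^r|$ has a Mayer--Vietoris class in $H^1(\ell,-)$. Let $[s]\in\Pi_C$ be its image under $\Gy_\ell$. By transitivity of Gysin maps, for a suitable choice of sign,
\[
A(F)=[\phi(t)],\qquad\phi(t)=\Phi\,\vartheta/z .
\]

Let $\gamma\in B(\Z_p)$ be close to $1$, with block $\left(\begin{smallmatrix}a&b\\0&*\end{smallmatrix}\right)$ in the positions $g,g+1$, and put $c=1+bz/a$. Along $\ell$ the cocycle $j(\gamma,z)$ takes values in $B$, with diagonal part that of $\gamma\alpha^\vee(c)$. Say that $s$ has \emph{type} $(\mu,n)$ if $\gamma^{-1}s\equiv\mu(\gamma)^{-1}c^{-n}s$ modulo $I_\ell$ for all such $\gamma$. From \eqref{law} and a computation with $2\times2$ matrices we find:
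\[
\begin{array}{c|c|c|c|c|c}
s&\Phi&\vartheta&z&e_1&e_2\\\hline
\text{type}&(\kappa_t,\ g+t_g)&(\alpha-2\rho_n,\ 1-g)&(\alpha,\ 1)&(\alpha-\varpi,\ 0)&(-\varpi,\ -1)
\end{array}
\]
So $\phi(t)$ has type $(\lambda_t,t_g)$. We shall cancel the factor $c^{-t_g}$.

\textbf{Step 2.} Let $U'\subset G_rx_0$ be the rational subset $|z|=|p^r|$. Its preimage in the minimal compactification at infinite level is affinoid perfectoid, and sections of $(\det\omega)^2$ of finite level are dense over it (\cite[Theorem III.3.18]{Sch}). As $e_1e_2$ has no zeros on $U'$, there is a section $\eta$ of finite level, defined over a finite extension $E$, with $|e_1e_2/\eta-1|\leq|p^2|$.

The Weil pairing, compared with a fixed generator of $\Z_p(1)$, gives a locally analytic function $\mathbf w:\cX\to\Z_p^\times$. It satisfies $\gamma\mathbf w=\nu(\gamma)\mathbf w$ and $\sigma\mathbf w=\chi(\sigma)^{-1}\mathbf w$. Put
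\[
L=\log(e_1e_2/\eta)-\log\mathbf w\in\sO(U').
\]
Then $\sigma L=L+\log\chi(\sigma)$ for $\sigma\in G_E$. An open subgroup fixes $\eta$, and $\alpha-2\varpi-\nu=-2(\varepsilon_1+\cdots+\varepsilon_{g-1})$. So the formal series $\exp(t_gL)$ has type $\big(-2t_g(\varepsilon_1+\cdots+\varepsilon_{g-1}),\,-t_g\big)$. Therefore
\[
\phi'=\phi(t_1+2t_g,\ldots,t_{g-1}+2t_g,t_g)\cdot\exp(t_gL)
\]
has type $(\lambda_t,0)$. It is congruent to $\phi(t)$ modulo $t_g$, and $\sigma\phi'=\chi(\sigma)^{t_g}\phi'$.

Thus an open subgroup $B'\subset B(\Z_p)$ acts on $[\phi']$ through $\lambda_t$. Let $A'$ be the average of $\lambda_t(b)^{-1}b[\phi']$ over $B(\Z_p)/B'$. This averaging commutes with $G_E$ and fixes $A(F)$, so $A'$ has the required properties.
\end{proof}

\section{Galois representations and classicality}\label{s:galois}

From now on $f$ is a cuspidal eigenform of weight $\kappa$, Iwahori level and finite slope.

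\subsection{Finite slope cohomology}

For an ideal $I\subset R$ of finite codimension, let $\Pi_I$ be the subspace of $\Pi\otimes R/I$ on which $B(\Z_p)$ acts through $\lambda_t$. We recall two facts from the theory of Jacquet modules (\cite[\S 4.2]{EmJ}, \cite[\S\S 2.3--2.4]{EmI}).

First, for strictly dominant $\delta$, the space $\Pi_I$ is a union of Banach spaces on which $U_\delta$ is compact. The generalised eigenspace $\Pi_{I,f}$ for the eigenvalues of $f$ is finite dimensional, and is the image of a canonical projector. The projector commutes with $\cH$, with $G_\Q$, with change of $I$, and with extension of scalars to $C$.

Second, after shrinking $\cU$ there is a finite $R$-module $J$, with an action of $\cH$ and a commuting continuous action of $G_\Q$, such that $\Hom_R(J,R/I)\subset\Pi_I$ for all $I$. The $U_\delta$ are invertible on $J$, and $\Hom_R(J,R/I)=\Pi_{I,f}$ when $I=(t)^n$. Put
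\[
H=\Hom_R(J,R),\qquad\widehat H=H\otimes_RC[[t]]=\Hom_R(J,C[[t]])\subset\Pi_C[[t]].
\]
These modules are torsion free. The Sen operators of the $H/(t)^nH$ give a $C[[t]]$-linear endomorphism $\Theta$ of $\widehat H$. It is the restriction of the Sen operator of $\Pi_C$.

By Lemma \ref{Afamily}(i), $A$ maps $\fF$ to $\widehat H$. Apply the projector to the class of Proposition \ref{congruence}, and extend linearly. For each $F\in\fF$ we obtain $A'\in\widehat H$ with
\begin{equation}\label{key}
\Theta A(F)=0,\qquad\Theta A'=t_gA',\qquad A'-A(F)\in t_g\widehat H .
\end{equation}

\begin{proof}[Proof of Theorem \ref{obstruction}(ii)]
Take $F$ specialising to $f$. Then $\Theta\big((A'-A(F))/t_g\big)=A'$, and $A'$ has constant term $\iota(f)$. Let $w$ be the constant term of $(A'-A(F))/t_g$.
\end{proof}

For this $F$ we have $A_+(F)\neq0$ by Proposition \ref{residue}. So $A(F)\neq0$ by Lemma \ref{Afamily}(ii), and $H\neq0$. Let $\T$ be the $R$-subalgebra of $\End_R(H)$ generated by $\cH$. It is finite and torsion free over $R$, and $f$ gives its only point above $t=0$. So $\widehat\T=\T\otimes_RC[[t]]$ is a local ring.

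\subsection{The spin representation}

Assume for the rest of the paper that $r_f$ has Zariski dense image in $\SO=\SO_{2g+1}$. Let $S$ be the spin representation of $\GSpin=\GSpin_{2g+1}$, and put $P_c(X)=\det(X-c\mid S)$.

Let $k'_1\geq\cdots\geq k'_g>g$. Define $\lambda'$, $h'_i$ and $h'$ as before, and let $V_{\lambda'}$ be the algebraic representation of highest weight $\lambda'$. We use the following facts on $H^d(V_{\lambda'}^\vee)$, the \'etale cohomology of the open Siegel variety in the limit over levels at $p$.
\begin{enumerate}
\item[(C1)] Each system of eigenvalues in $H^d(V_{\lambda'}^\vee)$ has a self-dual semisimple Galois representation of dimension $2g+1$ and determinant $1$, matching the Satake parameters for $\mathrm{Sp}_{2g}$. It is reducible if the system occurs in non-cuspidal cohomology. If it is irreducible, its Sen weights are $0,\pm h'_i$. If moreover the automorphic representation is unramified at $p$, it is crystalline and $\varphi$ has the Satake parameters at $p$ as eigenvalues. See \cite[\S V.1]{Sch} and \cite[Theorem 2.1.1]{BLGGT}, and \cite{Fra,HLTT} for the non-cuspidal part. Like the existence of $r_f$, this uses Arthur's classification \cite{Art}.
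\item[(C2)] For $l\nmid Np$, let $c_l\in\GSpin$ be the Satake parameter, in a suitable normalisation independent of $k'$. Then $P_{c_l}$, viewed as a polynomial over $\cH$, kills $\mathrm{Frob}_l$ (\cite[VII.4]{FC}).
\item[(C3)] The Sen weights of $H^d(V_{\lambda'}^\vee)$ are among the sums $\sum_{i\in I}h'_i$ for $I\subset\{1,\ldots,g\}$ (\cite[Theorem VI.6.2]{FC}). Holomorphic forms correspond to $I=\emptyset$, since $V_{\lambda'}^\vee$ has lowest weight $-\sum(k'_i-g-1)\varepsilon_i+d\nu$ and $\nu$ corresponds to $\Q_p(1)$.
\end{enumerate}

The next lemma is a variant of a criterion of J. Nekov\'a\v r \cite{Nek}.

\begin{Lemma}\label{nekovar}
Let $V\neq0$ be a finite dimensional vector space over an algebraically closed field of characteristic zero. Let $\Gamma\subset\GL(V)\times\GSpin$ be a connected closed subgroup whose image in $\GSpin$ contains $\Spin$. Suppose that $P_c(a)=0$ or $P_{-c}(a)=0$ for a Zariski dense set of $(a,c)\in\Gamma$. Then $V$ is a direct sum of copies of $S$ as a representation of $\Gamma$.
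\end{Lemma}

\begin{proof}
As $\Gamma$ is irreducible, one of the two identities holds on all of $\Gamma$. It is the first, since $P_{-1}(1)\neq0$. By Levi's theorem $\Spin$ lifts to $\Gamma$. Its weights on $V$ are then weights of $S$. These form a single Weyl orbit, so $V|_{\Spin}$ is a sum of copies of $S$.

The kernel of $\Gamma\to\GSpin$ is killed by $P_1$, hence unipotent. Its Lie algebra is a $\Spin$-submodule of $\End(V)$, with weights in the root lattice. If it were non-zero, it would contain a nilpotent $X\neq0$ commuting with a maximal torus. For generic $c$ in this torus, the element $c\exp(X)$ would be killed by the separable polynomial $P_c$, which is impossible. So $\Gamma$ is a reductive subgroup of $\GSpin$, and the argument with weights applies to $\Gamma$ itself.
\end{proof}

\begin{Proposition}\label{spin}
After shrinking $\cU$, the ring $\T$ is reduced and $r_f$ deforms to $r:G_\Q\to\SO(\T)$. On an open subgroup $G'\subset G_\Q$, the representation $r$ has a continuous lift $\tilde r$ to $\GSpin(\T)$ with the following properties.
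\begin{enumerate}
\item[(i)] The map $\T[G']\to\End(S)\otimes\T$ is surjective, and $H\cong S\otimes H_0$ for a $\T$-module $H_0$, with $G'$ acting through $\tilde r$.
\item[(ii)] The Sen operator of $S\circ\tilde r$ has characteristic polynomial $\prod_I\big(X-\sum_{i\in I}(h_i+t_i)\big)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\textbf{Step 1.} Consider the algebraic weights $k'\in\cU$ which are far from all walls, at which $J$ is locally free, and at which the element of Theorem \ref{input}(v) does not vanish. They are Zariski dense in every neighbourhood of an algebraic weight. We call the points of $\T$ above them \emph{classical}. They are Zariski dense because $\T$ is torsion free over $R$.

The slopes on $J$ are bounded. So the fibre of $H$ at $k'$ has non-critical slope and consists of locally algebraic vectors (\cite[\S 4.4]{EmJ}). By Theorem \ref{input}(v), the spectral sequence
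\[
\mathrm{Ext}^i_\fg(V_{\lambda'},\widetilde H^{j,\mathrm{la}})\Rightarrow H^{i+j}(V^\vee_{\lambda'})
\]
of \cite[\S 2.2]{EmI} gives $\Hom_\fg(V_{\lambda'},\Pi)=H^d(V_{\lambda'}^\vee)$. Hence the fibre embeds into $H^d(V_{\lambda'}^\vee)$.

By (C1) and \cite[Proposition 7.1.1]{Che}, there is a pseudocharacter with values in $\T_{\mathrm{red}}$ which specialises to $\mathrm{tr}\,r_f$. After shrinking $\cU$ it is absolutely irreducible everywhere. The classical fibres of $H$ are then cuspidal, so the Hecke operators away from $p$ act semisimply on them.

At a classical point, the eigenvalue of $U_{\mu(p)}$ is $p^{\langle\lambda'+\rho,\mu\rangle}\psi(\mu(p))$, where $\psi$ is an unramified character such that the component at $p$ occurs in the normalised induction of $\psi$. These eigenvalues have bounded valuations and $k'$ is far from the walls. So $\psi$ is regular and its induction is irreducible. Thus the component at $p$ is unramified, and the $U_\delta$ act semisimply. A nilpotent element of $\T$ therefore kills all classical fibres of $H$, and is zero.

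\textbf{Step 2.} After shrinking, the pseudocharacter comes from a representation $r$ over $\T$, unique up to conjugation (\cite[Chapter 1]{BC}). It is self-dual of odd dimension and determinant $1$, hence special orthogonal. By Hensel's lemma we may assume that the form is split. By (C1) its Sen weights are $0,\pm(h_i+t_i)$. The adjoint representation of $r_f$ is absolutely irreducible and $r_f$ has infinite image. The same then holds at each generic point of $\T$, so $r$ has Zariski dense image there.

The spinor norm of $c_l$ is a power of $l$ times a central Hecke operator. Rational central elements act trivially on the tower, so these norms are the values at $\mathrm{Frob}_l$ of a continuous character $\omega_0:G_\Q\to\T^\times$. The map $\GSpin\to\SO\times\mathbf G_m$ is \'etale with kernel $\pm1$. Hence $(r,\omega_0)$ lifts to a continuous homomorphism $\tilde r$ on an open subgroup $G'$.

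Let $K$ be an algebraic closure of the residue field at a generic point of $\T$. Let $\Gamma$ be the Zariski closure of the image of $G'$ in $\GL(H\otimes_\T K)\times\GSpin$. Shrinking $G'$, we may assume that $\Gamma$ is connected for each generic point. For $\mathrm{Frob}_l\in G'$, the semisimple part of $\tilde r(\mathrm{Frob}_l)$ is conjugate to $\pm c_l$. By (C2) and Chebotarev's theorem, Lemma \ref{nekovar} applies.

As $H$ embeds into the product of its generic fibres, $\T[G']$ acts on $H$ through its image in $\End(S)\otimes\T$. By the theorems of Burnside and Nakayama, this image is everything after shrinking $\cU$. Morita equivalence gives (i).

Finally, let $w_0\in\T$ be the Sen weight of $\omega_0$. At a classical point the Sen weights of $S\circ\tilde r$ are $\frac12(w_0+\sum\pm h'_i)$. By (C3) they are integers between $0$ and $h'$, so $w_0=h'$ there. By density $w_0=h+\sum t_i$, and (ii) follows.
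\end{proof}

\subsection{The Sen operator}

We also write $\Theta$ for the Sen operator on $S\otimes\widehat\T$. It is the sum of the Sen operator $\Theta_r\in\mathfrak{so}\otimes\widehat\T$ of $r$ and the scalar $h_t/2$, where $h_t=h+\sum t_i$. Among the eigenvalues in Proposition \ref{spin}(ii), only $0$ and $t_g$ are non-units. So $S\otimes\widehat\T=W\oplus W'$, where $W$ is free of rank two, $\Theta|_W$ has characteristic polynomial $X(X-t_g)$, and both $\Theta$ and $\Theta-t_g$ are invertible on $W'$.

Let $\T'$ be a quotient of $\T/(t)$. Over $\T'\otimes C$, the operator $\Theta_r$ is the sum of a semisimple operator with eigenvalues $0,\pm h_i$ and of its nilpotent restriction to the rank three generalised kernel. The Lie algebra $\mathfrak{so}_3$ of that kernel acts faithfully on $W$. Hence
\begin{equation}\label{HT}
r\otimes\T'\text{ is Hodge--Tate at }p\iff\Theta=0\text{ on }W\otimes_\T\T' .
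\end{equation}

\begin{Lemma}\label{triangular}
Suppose that (R) holds, or that $r_f$ is not Hodge--Tate. Then there are a basis $w_1,w_2$ of $W$ and an element $\beta\in\widehat\T$ such that
\[
\Theta w_1=t_gw_1,\qquad\Theta w_2=\beta w_1 .
\]
\end{Lemma}

\begin{proof}
If $r_f$ is not Hodge--Tate, then $\Theta|_W$ has a cyclic vector $w_2$ by \eqref{HT}. Take $w_1=\Theta w_2$.

Suppose that (R) holds, and consider the family $\Lambda=\wedge^gr\otimes\chi^{-h_t}$ over $\T$. It is absolutely irreducible at $f$, and hence at the generic points. At a classical point it is crystalline with smallest filtration jump $0$, and the other jumps are at least $h'_g$. Moreover $U_{\delta_0}=p^{h'}\psi(\delta_0)$ is an eigenvalue of $\varphi$ there, by (C1).

We apply Kisin's theorem on crystalline periods in the form \cite[Theorem 3.3.3]{BC}. For such a family it says that $D^+_{\mathrm{cris}}(-)^{\varphi=U_{\delta_0}}$ is non-zero at every point. If it has dimension one at a point, then it is free of rank one over every Artinian quotient of the local ring at that point. By (R) this applies to each $\T/(t)^n$. A count of lengths shows that the transition maps are surjective and that generators are non-zero modulo the maximal ideal. Apply $B^+_{\mathrm{cris}}\to C$ to a compatible system of generators. By the condition on $\mathrm{Fil}^1$, we obtain a unimodular vector in $\wedge^gr\otimes\widehat\T$ on which $\Theta_r$ acts by $h_t$.

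As a representation of $\Spin$, the $g$-th exterior power of the standard representation is a summand of $\mathrm{Sym}^2S^\vee$. So this vector is a bilinear form $b$ on $S\otimes\widehat\T$, non-zero modulo the maximal ideal, with
\[
b(\Theta w,w')+b(w,\Theta w')=0 .
\]
Over the fraction field of $C[[t]]$ the operator $\Theta$ is diagonalisable, and two of its eigenvalues add up to zero only if both are zero. As $\widehat\T$ is torsion free, $b(\Theta w,w')=0$ for all $w,w'$. Choose $w'$ such that $q=b(-,w')$ is unimodular. Since $q\circ\Theta=0$, the form $q$ vanishes on $W'$ and maps $W$ onto $\widehat\T$. Let $w_1$ generate its kernel in $W$, and let $q(w_2)=1$. Then $\Theta W\subset\widehat\T w_1$, and the trace of $\Theta|_W$ is $t_g$.
\end{proof}

\subsection{Proof of the classicality theorem}

\begin{Theorem}\label{refined}
Suppose that (R) holds, or that $r_f$ is not Hodge--Tate. Then $\cH$ acts on $S^\dagger_f$ through $\T/(t)$, and a form $f'\in S^\dagger_f$ is classical if and only if $\beta f'=0$. If $f'$ is defined over $E$, this holds if and only if $r\otimes\T/\mathrm{Ann}(f')$ is Hodge--Tate at $p$.
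\end{Theorem}

\begin{proof}
\textbf{Step 1.} Put $\widehat H_0=H_0\otimes_RC[[t]]$, which is torsion free. For $F\in\fF$, the elements $A(F)$ and $A'$ of \eqref{key} lie in $W\otimes_{\widehat\T}\widehat H_0$. The equation $\Theta A'=t_gA'$ forces the $w_2$-coordinate of $A'$ to vanish. So the $w_2$-coordinate of $A(F)$ equals $t_g\,m(F)$ for a unique $m(F)\in\widehat H_0$. The equation $\Theta A(F)=0$ then determines the other coordinate:
\begin{equation}\label{formula}
A(F)=(t_gw_2-\beta w_1)\otimes m(F)=(t_g-\Theta)\,v(F),\qquad v(F)=w_2\otimes m(F).
\end{equation}
By uniqueness, $m$ and $v$ are linear over $\cH\otimes C[[t]]$. The constant term of $v(F)\in\Pi_C[[t]]$ depends only on $F$ modulo $(t)$. It defines an $\cH$-linear map $v_0:S^\dagger_f\to\Pi_C$.

\textbf{Step 2.} We show that $v_0$ is injective. Suppose that $F$ specialises to $f'$ and $v_0(f')=0$. Restrict to the line $t=(0,\ldots,0,s)$ and write $v(F)=sv'+O(s^2)$. Then $v'$ is a highest weight vector of weight $\lambda$ with $\Theta^2v'=0$, and $A(F)=-s\Theta v'+O(s^2)$. By Lemma \ref{Afamily}(ii) and \eqref{simplezero}, $f'_+(v_+)$ is a multiple of $\tau_+(\Theta v')$.

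By Theorem \ref{input}(iii), $\Theta$ comes from $Z(\fm)$. So $\tau_+\Theta=\Theta'\tau_+$ for an element $\Theta'\in Z(\fm)$ acting on $\sO(-1)$. Now $\tau_+(v')$ is a highest weight vector of weight $\lambda+\varpi$, so $Z(\fg)$ acts on it through a regular character. The algebra $Z(\fm)$ is finite \'etale over $Z(\fg)$ at such a character. It therefore acts semisimply on $Z(\fm)\tau_+(v')$. Since $\Theta'^2\tau_+(v')=0$, we get $\Theta'\tau_+(v')=0$. Thus $f'_+=0$, and $f'=0$ by Proposition \ref{residue}.

In particular, $\cH$ acts on $S^\dagger_f$ through $\T/(t)$, and $\widehat\T$ acts through $\widehat\T/(t)$.

\textbf{Step 3.} The elements of $\widehat H$ with zero constant term form a submodule stable under $\cH$ and the $C$-linear action of $G'$. By Proposition \ref{spin}(i) it is stable under $\End(S)\otimes\widehat\T$. By \eqref{formula}, $-\iota(f')$ is the constant term of $w_1\otimes\beta m(F)$. So it vanishes if and only if the constant term of $w_2\otimes\beta m(F)$ does, and the latter is $v_0(\beta f')$. By Step 2 and Theorem \ref{obstruction}(i), $f'$ is classical if and only if $\beta f'=0$. The last assertion follows from \eqref{HT}.
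\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{refined} to $f'=f$. If $r_f$ is not Hodge--Tate, it shows that $f$ is not classical, which is (i). Under (R) it gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{ordinary}]
At the classical points near $f$, the Newton and Hodge polygons of $r$ agree. Interpolating traces gives the stated semisimplification of $r_f|_{G_{\Q_p}}$, with the $\psi_i(\mathrm{Frob}_p)$ being ratios of eigenvalues of the $U_\delta$. The constituents of $(\wedge^gr_f)(-h)$ are therefore crystalline characters. Exactly three of them have slope zero, namely $\psi_1\cdots\psi_{g-1}\psi_g^n$ for $n\in\{-1,0,1\}$. They are distinct because $\psi_g^2\neq1$. As $u$ is a unit, its eigenspace has dimension at most one and meets $\mathrm{Fil}^1$ trivially. So (R) holds and Theorem \ref{main} applies.
\end{proof}

\end{document}
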